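# Optimal Lifted Linear Approximation of Convex Bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^d$ be a convex body with centroid at the origin, and let $0<\varepsilon\le 1/2$. An $\varepsilon$-approximation of $K$ is a set $Q$ with $K\subseteq Q\subseteq(1+\varepsilon)K$. An approximating polytope needs about $\varepsilon^{-(d-1)/2}$ facets in the worst case. We determine how much is saved when $Q$ may be the projection of a polytope of higher dimension.

There are three results. **(i)** Every $K$ has an $\varepsilon$-approximation that is the projection of a polytope with at most $C^d\varepsilon^{-(d-1)/4}\log(1/\varepsilon)$ facets. No smoothness or curvature is assumed. **(ii)** The exponent $(d-1)/4$ is optimal for every $d\ge2$. It remains optimal for semidefinite lifts whose size is counted in matrix entries. **(iii)** For a superlinear convex function $\varphi$, the kernel $\exp(\langle x,u\rangle-\varphi(x)-\varphi^*(u))$ defines an operator on $L^2(\mathbb R^d)$ whose norm is bounded independently of $\varphi$. This inequality takes the place of positive curvature in the proof of (i).

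## 1. Introduction

Auxiliary variables can shorten the description of a convex set dramatically. A *lifted linear program (LP)* for a polytope $P\subset\mathbb R^d$ is a system of linear equations and inequalities in variables $(x,y)$ whose solution set projects onto $P$. Its *size* is the number of inequalities. The least possible size is the *extension complexity* $\operatorname{xc}(P)$.

For instance, a polygon approximating the disc within $\varepsilon$ has at least a constant times $\varepsilon^{-1/2}$ edges. Ben-Tal and Nemirovski [BN] found a lifted LP of size $O(\log(1/\varepsilon))$ with the same accuracy. Their construction depends on the symmetry of the disc, which leaves the following problem.

**Question.** *How large must a lifted LP be in order to approximate an arbitrary convex body in $\mathbb R^d$ within $\varepsilon$?*

Without auxiliary variables the answer is classical. Dudley [D] and Bronshtein and Ivanov [BI] obtained the optimal order $\varepsilon^{-(d-1)/2}$ in fixed dimension. Following work of Barvinok [B], Naszódi, Nazarov and Ryabogin [NNR] proved that $C^d\varepsilon^{-(d-1)/2}$ vertices suffice in every dimension. Approximation by projections is discussed in the survey of Barvinok and Veomett [BV].

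With auxiliary variables less is known. Shitov [S] proved $\operatorname{xc}(P)\le147n^{2/3}$ for $n$-gons, which gives the order $\varepsilon^{-1/3}$ when $d=2$. Black, Hertrich, Kober and Loho [BHKL] reach order $\sqrt n$ for polygons when a Minkowski summand may also be subtracted.

The closest earlier work is that of Kwan, Sauermann and Zhao [KSZ]. They proved that random polytopes in a ball of fixed dimension, and polygons inscribed in a circle, have extension complexity $O(\sqrt n)$, where $n$ is the number of vertices. They tentatively conjectured the same for all polytopes of fixed dimension. That conjecture would imply the order $\varepsilon^{-(d-1)/4}$ for every convex body. For arbitrary bodies with $d\ge3$, we know of no earlier bound with an exponent below $(d-1)/2$.

We prove the predicted exponent unconditionally. Throughout, $d\ge2$, and $C,c>0$ are absolute constants that may change from line to line.

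**Theorem 1.1.** *Let $K\subset\mathbb R^d$ be a convex body with centroid at the origin, and let $0<\varepsilon\le1/2$. There is a polytope $P$ with $K\subseteq P\subseteq(1+\varepsilon)K$ and*
$$\operatorname{xc}(P)\le C^d\,\varepsilon^{-(d-1)/4}\log(1/\varepsilon).$$

*Remark.* In particular, every convex body inside the unit ball is within Hausdorff distance $2\varepsilon$ of a polytope satisfying this bound.

**Corollary 1.2.** *Let $A$ be a matrix of rank $r\ge2$ with entries in $[0,1]$, and let $0<\varepsilon\le1/2$. The matrix $(A_{ij}+\varepsilon)$ has nonnegative rank at most $C^r\varepsilon^{-(r-1)/4}\log(1/\varepsilon)$.*

For the lower bound we allow more general lifts. A *semidefinite lift with $m$ entries* represents a set as a projection of the solutions of linear equations and linear matrix inequalities of sizes $r_1,\dots,r_s$, where $\sum r_i^2=m$. A lifted LP of size $m$ is the case in which all $r_i=1$.

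**Theorem 1.3.** *For all $d\ge2$ and $0<\varepsilon\le1/2$ there is a symmetric convex body $K\subset\mathbb R^d$ such that every semidefinite lift of every $\varepsilon$-approximation of $K$ has at least*
$$c^d\,\varepsilon^{-(d-1)/4}\big/\sqrt{\log(1/\varepsilon)}$$
*entries.*

We work with the slack in a supporting inequality, which Helton and Nie [HN] wrote as a twice integrated Hessian to prove semidefinite representability. For a convex function $\varphi$ with Legendre transform $\varphi^*$, put
$$D(x,u)=\varphi(x)+\varphi^*(u)-\langle x,u\rangle\ \ge 0. \tag{1.1}$$
If $\varphi$ is smooth and $u=\nabla\varphi(z)$, then
$$D(x,u)=(x-z)^T\Big(\int_0^1\!\!\int_0^t\nabla^2\varphi(z+s(x-z))\,ds\,dt\Big)(x-z).$$
Under a curvature hypothesis, Helton and Nie bound the middle matrix above and below by fixed multiples of the identity. This gives certificates whose complexity is independent of the supporting hyperplane.

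A general convex body admits no such bounds. We use sublevel sets of the second difference of $\varphi$ to define cells adapted to the body. We also split $D$ into $d$ slacks of one variable, each a twice integrated second derivative. The splitting yields the following uniform estimate.

**Theorem 1.4.** *Let $\varphi:\mathbb R^d\to\mathbb R$ be convex with $\varphi(x)/\|x\|_2\to\infty$ as $\|x\|_2\to\infty$. For $\eta>0$ and nonnegative $f,g\in L^2(\mathbb R^d)$,*
$$\iint e^{-D(x,u)/\eta}f(x)g(u)\,dx\,du\le(2\pi^2\eta)^{d/2}\|f\|_{L^2}\|g\|_{L^2}.$$

Several other ingredients are borrowed. Sharing one set of auxiliary variables among many pieces of the boundary comes from [S] and [KSZ], as does replacing a group of inequalities by a few enclosing ones. Our cells are scaled projections of Macbeath regions of an epigraph. Lemma 4.1 is a form of the volume duality between caps used in [AAFM] and [NNR]. The lower bound follows the rounding method of Rothvoß [R] and of Briët, Dadush and Pokutta [BDP]. To our knowledge, Theorem 1.4 and the incidence bound that it implies (Proposition 2.2) are new.

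We write $|E|$ for volume, $\#E$ for cardinality and $E^\circ$ for the polar. The following facts about a convex body $E\subset\mathbb R^d$ will be used.

- **(V1)** If $E$ has centroid $0$, then $|E||E^\circ|\le(C/d)^d$ (Blaschke–Santaló).
- **(V2)** If $E=-E$, then $|E||E^\circ|\ge(c/d)^d$ [BM].
- **(V3)** $|E-E|\le4^d|E|$ [RS]. If $z$ is the centroid of $E$, then $|(E-z)\cap(z-E)|\ge2^{-d}|E|$ [MP].

Section 2 builds the lifted LP and states the results that justify it. Section 3 proves Theorem 1.4, and Section 4 estimates the volumes of cells. Section 5 completes the upper bounds. The lower bound is in the appendix, Section 6, and Section 7 concludes.

## 2. The lifted linear program

### 2.1. Cells and nets

Let $\|\cdot\|$ and $\|\cdot\|_*$ be the gauges of $K$ and $K^\circ$. They need not be symmetric. Except in Section 3, we take
$$\varphi(x)=\tfrac12\|x\|^2,\qquad \varphi^*(u)=\tfrac12\|u\|_*^2 .$$
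Write $\ell_u(x)=1-\langle x,u\rangle$. Since $\langle x,u\rangle\le\|x\|\|u\|_*$, we have
$$D(x,u)\ge\tfrac12(\|x\|-\|u\|_*)^2,\qquad D=\ell_u(x)\ \text{ on }\ \partial K\times\partial K^\circ. \tag{2.1}$$

Consider the second difference
$$\Delta_x(h)=\varphi(x+h)+\varphi(x-h)-2\varphi(x).$$
For smooth $\varphi$ it is the integrated Hessian $\int_{-1}^1(1-|t|)\,h^T\nabla^2\varphi(x+th)h\,dt$. The *cell* of $x$ at scale $\delta\in(0,1]$ is the convex body
$$Z_\delta(x)=x+\tfrac19\{h:\Delta_x(h)\le\delta\}.$$

**Lemma 2.1.** *For all $z\in Z_\delta(x)$ and $v\in\mathbb R^d$,*
$$\frac89\le\frac{D(z,v)+\delta}{D(x,v)+\delta}\le\frac{10}9 .$$

*Proof.* Write $z=x+h/9$ with $\Delta_x(h)\le\delta$. The function $q(t)=D(x+th,v)+\delta$ is convex and at least $\delta$. It satisfies $q(1)+q(-1)\le2q(0)+\delta$, so $q(\pm1)\le2q(0)$. Convexity now gives $|q(1/9)-q(0)|\le q(0)/9$. $\square$

For $x\in\partial K$ and $z\in Z_\delta(x)$ it follows that
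$$D(z,v)\le2D(x,v)+\delta,\qquad \big|\|z\|-1\big|<\tfrac12\sqrt\delta. \tag{2.2}$$
For the second inequality, choose $v\in\partial K^\circ$ with $\langle x,v\rangle=1$. Then $D(z,v)\le\delta/9$, and (2.1) applies.

Cells of points $u\in\partial K^\circ$ are defined in the same way from $\varphi^*$, and they have the same properties.

A finite subset of $\partial K$ or of $\partial K^\circ$ is *$\delta$-separated* if its cells at scale $\delta$ are pairwise disjoint. A *$\delta$-net* of a subset $E$ of either boundary is a maximal $\delta$-separated subset of $E$. The cell of each point of $E$ meets the cell of some net point. For $u\in E\subseteq\partial K^\circ$, Lemma 2.1 therefore gives a net point $p$ with
$$|\ell_u(x)-\ell_p(x)|\le\tfrac14(\ell_p(x)+\delta)\qquad\text{for all }x\in\partial K. \tag{2.3}$$

The same comparison for a $\delta$-net $V$ of $\partial K$, applied at a point where $\ell_u$ vanishes, shows that
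$$\text{for every }u\in\partial K^\circ\text{ there is }a\in V\text{ with }\ell_u(a)\le\delta/4. \tag{2.4}$$
This also holds with $K$ and $K^\circ$ exchanged.

**Proposition 2.2.** *Let $0<\varepsilon\le\delta\le1$.*

*(a) A $\delta$-separated subset of $\partial K$ or $\partial K^\circ$ has at most $C^d\delta^{-(d-1)/2}$ points. In particular, nets exist.*

*(b) If $V\subset\partial K$ is $\varepsilon$-separated and $U\subset\partial K^\circ$ is $\delta$-separated, then*
$$\#\{(a,p)\in V\times U:\ \ell_p(a)\le18\delta\}\le C^d\varepsilon^{-(d-1)/2}.$$

*Remark.* For a ball, each $a$ occurs in boundedly many of these pairs when $d$ is fixed. In general this fails on both sides at once. On a base of the cone of $3\times3$ positive semidefinite matrices, for example, each $a$ of rank one is near many $p$, and each $p$ of rank one is near many $a$. Part (b) says that the total count is still no larger than for the ball, up to the factor $C^d$.

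### 2.2. The construction

Fix an $\varepsilon$-net $V$ of $\partial K$ and put $M=\lceil\varepsilon^{-(d-1)/4}\rceil$. Let $\delta_j=2^j\varepsilon$ for $0\le j\le J$, where $J$ is determined by $1/2<\delta_J\le1$.

*Step 1: a scale for each inequality.* For $u\in\partial K^\circ$ set
$$n_j(u)=\#\{a\in V:\ \ell_u(a)\le9\delta_j\}.$$
Let $E_*$ consist of those $u$ with $n_0(u)>M$. Let $E_j$ consist of those $u$ for which $j$ is the largest index with $n_j(u)\le M$. These sets partition $\partial K^\circ$.

Choose an $\varepsilon$-net of $E_*$ and a $\delta_j$-net of each $E_j$. Call their points *centres*, and write $\delta(p)$ for the scale of the net containing $p$. A centre is *crowded* if it lies in $E_*$, and *ordinary* otherwise. For an ordinary centre define
$$R(p)=\{a\in V:\ell_p(a)\le\delta(p)\}\ \subseteq\ N(p)=\{a\in V:\ell_p(a)\le9\delta(p)\}.$$
Then $\#N(p)\le M$.

*Step 2: enclosing inequalities.* For a centre $p$, consider the symmetric convex body
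$$\Omega=\{h:\ |\langle x,h\rangle|\le\ell_p(x)+\delta(p)\ \text{ for all }x\in\partial K\}.$$
The usual volume argument gives $H\subset\Omega$ with $\#H\le5^d$ and $\Omega\subseteq H+\Omega/2$. Comparing support functions shows that $\Omega/2\subseteq\operatorname{conv}H$. Put $W(p)=p+H/2$.

By (2.3), every $u\in\partial K^\circ$ lies in $\operatorname{conv}W(p)$ for some centre $p$. For $w\in W(p)$ and $a\in V$ we have
$$\tfrac12\big(\ell_p(a)-\delta(p)\big)\le\ell_w(a)\le\tfrac12\big(3\ell_p(a)+\delta(p)\big). \tag{2.5}$$

*Step 3: colourings.* Take maps $\chi_1,\dots,\chi_T:V\to\{1,\dots,4M\}$. For an ordinary centre $p$ and $a\in R(p)$, let
$$G(p,a)=\{t:\ \chi_t(a)\ne\chi_t(b)\text{ for all }b\in N(p)\setminus\{a\}\}.$$
We require that
$$\#G(p,a)\ge T/2\qquad\text{for all such }p,a. \tag{2.6}$$

*Step 4: the program.* The auxiliary variables are $y_{t,k}$, for $1\le t\le T$ and $1\le k\le4M$. Define the linear forms
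$$\lambda_{p,a}(y)=\frac1{\#G(p,a)}\sum_{t\in G(p,a)}y_{t,\chi_t(a)} .$$
The lifted LP is
$$
\begin{aligned}
&y_{t,k}\ge0,\qquad \sum\nolimits_k y_{t,k}=1,\\
&\ell_w(x)\ge-\varepsilon/2 &&(p\text{ crowded},\ w\in W(p)),\\
&\ell_w(x)\ge\sum_{a\in R(p)}\lambda_{p,a}(y)\,\ell_w(a) &&(p\text{ ordinary},\ w\in W(p)).
\end{aligned}\tag{2.7}
$$
Let $Q$ be the projection of its solution set to the $x$ variables.

**Theorem 2.3.** *The colourings can be chosen so that (2.6) holds and (2.7) has size at most $C^d\varepsilon^{-(d-1)/4}\log(1/\varepsilon)$. Moreover,*
$$(1-\varepsilon/4)K\subseteq Q\subseteq(1+\varepsilon/2)K.$$

Proposition 2.2 and Theorem 2.3 are proved in Section 5.

## 3. An $L^2$ bound for the integrated Hessian

In this section $\varphi$ is any function as in Theorem 1.4. Expanding (1.1) gives
$$\langle z-x,\,v-u\rangle=D(z,u)+D(x,v)-D(x,u)-D(z,v)\le D(z,u)+D(x,v). \tag{3.1}$$

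We begin with one variable. The argument adapts the Schur test proof of Hilbert's inequality.

**Lemma 3.1.** *Let $\varphi:\mathbb R\to\mathbb R$ be convex and superlinear. The operator with kernel $e^{-D(x,u)/\eta}$ has norm at most $\pi\sqrt{2\eta}$ on $L^2(\mathbb R)$.*

*Proof.* Fix $\delta>0$. The sets $\{v:D(x,v)\le\delta\}$ and $\{z:D(z,u)\le\delta\}$ are compact intervals of positive length. Call these lengths $\sigma(x)$ and $\tau(u)$.

Let $[a,b]$ be the second interval and let $a<x<b$. If $D(x,v)\le\delta$, then (3.1) with $z=b$ and with $z=a$ gives
$$-\frac{2\delta}{x-a}\le v-u\le\frac{2\delta}{b-x}.$$
Hence $\sigma(x)\le2\delta\,\tau(u)/\big((x-a)(b-x)\big)$. Integrating the square root, and then arguing symmetrically, we get
$$\int_{D(x,u)\le\delta}\sqrt{\sigma(x)}\,dx\le\pi\sqrt{2\delta\,\tau(u)},\qquad
\int_{D(x,u)\le\delta}\sqrt{\tau(u)}\,du\le\pi\sqrt{2\delta\,\sigma(x)}.$$
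Apply Cauchy–Schwarz on $\{D\le\delta\}$ to the functions $f\cdot(\tau/\sigma)^{1/4}$ and $g\cdot(\sigma/\tau)^{1/4}$. This gives
$$\iint_{D\le\delta}f(x)g(u)\,dx\,du\le\pi\sqrt{2\delta}\,\|f\|_{L^2}\|g\|_{L^2}.$$
Finally, $e^{-D/\eta}=\int_0^\infty e^{-s}\mathbf 1\{D\le s\eta\}\,ds$ and $\int_0^\infty e^{-s}\sqrt s\,ds<1$. $\square$

*Proof of Theorem 1.4.* Put $\varphi_0=\varphi$ and take partial Legendre transforms:
$$\varphi_i(u_1,\dots,u_i,x_{i+1},\dots,x_d)=\inf_{x_1,\dots,x_i}\Big(\varphi(x)-\sum_{j\le i}x_ju_j\Big).$$
These functions are finite by superlinearity, and $\varphi_d=-\varphi^*$. Therefore $D=D_1+\dots+D_d$, where
$$D_i=\varphi_{i-1}(u_{<i},x_i,x_{>i})-\varphi_i(u_{<i},u_i,x_{>i})-x_iu_i .$$

Fix $u_{<i}$ and $x_{>i}$. The function $x_i\mapsto\varphi_{i-1}(u_{<i},x_i,x_{>i})$ is convex, being a partial infimum of a convex function. It is superlinear, and its Legendre transform is $u_i\mapsto-\varphi_i(u_{<i},u_i,x_{>i})$. So $D_i$ is a one-variable slack of the form (1.1) in $(x_i,u_i)$.

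Let $F_0=f$ and
$$F_i(u_{<i},u_i,x_{>i})=\int e^{-D_i/\eta}F_{i-1}(u_{<i},x_i,x_{>i})\,dx_i .$$
Apply Lemma 3.1 for each fixed $(u_{<i},x_{>i})$, square, and integrate over those variables. This gives $\|F_i\|_{L^2}\le\pi\sqrt{2\eta}\,\|F_{i-1}\|_{L^2}$.

Since $D_i$ does not involve $x_{<i}$, Tonelli's theorem shows that $F_d(u)=\int e^{-D(x,u)/\eta}f(x)\,dx$. The theorem follows by Cauchy–Schwarz. $\square$

We have $\mathbf 1\{D\le\delta\}\le e^d e^{-dD/\delta}$. Taking $\eta=\delta/d$ therefore gives the form that we shall use:
$$\iint_{D\le\delta}f(x)g(u)\,dx\,du\le(C\delta/d)^{d/2}\|f\|_{L^2}\|g\|_{L^2}. \tag{3.2}$$

## 4. Volumes of cells

We return to $\varphi=\frac12\|\cdot\|^2$. A small cell has a large set of nearly supporting slopes. This limits the number of small cells.

**Lemma 4.1.** *If $0<\delta\le1$ and $V\subset\partial K$ is $\delta$-separated, then*
$$\sum_{x\in V}\frac1{|Z_\delta(x)|}\le(Cd/\delta)^d\,\sqrt\delta\;|K^\circ| .$$
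*The same holds with $K$ and $K^\circ$ exchanged.*

*Proof.* For $x\in V$ let $\Sigma_x=\{v:D(x,v)\le\delta\}$. This is a convex body; let $c_x$ be its centroid. Put $S_x=(\Sigma_x-c_x)\cap(c_x-\Sigma_x)$.

We first show that
$$|Z_\delta(x)|\,|S_x|\ge(c\delta/d)^d. \tag{4.1}$$
Take $h\in\frac\delta2(\Sigma_x-\Sigma_x)^\circ$, and subgradients $v_0\in\partial\varphi(x)$ and $v\in\partial\varphi(x+h)$. Let $\mu=\max\{1,D(x,v)/\delta\}$. Since $D(x,\cdot)$ is convex and vanishes at $v_0$, the point $v_0+(v-v_0)/\mu$ lies in $\Sigma_x$. Thus $\langle h,v-v_0\rangle\le\mu\delta/2$, and
$$\varphi(x+h)-\varphi(x)-\langle h,v_0\rangle=\langle h,v-v_0\rangle-D(x,v)\le\delta/2.$$
Adding the same inequality for $-h$ gives $\Delta_x(h)\le\delta$. Hence $Z_\delta(x)\supseteq x+\frac\delta{18}(\Sigma_x-\Sigma_x)^\circ$. Now (V2) and (V3) give (4.1).

Next we show that a point $u$ lies in at most $C^d$ of the sets $c_x+S_x/2$. Put $Y=\{z:D(z,u)\le3\delta\}$, and suppose that $u\in c_x+S_x/2$. Then $D(x,u)\le\delta$, so $Z_\delta(x)\subseteq Y$ by (2.2).

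Also $u+S_x/2\subseteq\Sigma_x$. For $z\in Y$ and $s\in S_x$, inequality (3.1) then gives $\langle z-x,s/2\rangle\le4\delta$. Hence $Y\subseteq x+8\delta S_x^\circ$. By (V1) and (4.1),
$$|Y|\le(C\delta/d)^d/|S_x|\le C^d|Z_\delta(x)|.$$
The cells are disjoint, so at most $C^d$ points $x\in V$ have this property.

By (2.1), every $\Sigma_x$ lies in the shell $\{v:|\|v\|_*-1|\le\sqrt{2\delta}\}$, whose volume is at most $C^d\sqrt\delta\,|K^\circ|$. The overlap bound therefore gives $\sum_x|S_x|\le C^d\sqrt\delta\,|K^\circ|$. Combining this with (4.1) proves the lemma. The proof did not use the position of the centroid of $K$, so it also applies to $K^\circ$. $\square$

## 5. Proofs

### 5.1. Proof of Proposition 2.2

We prove (b) first. Let $I$ be the number of pairs in question, and put
$$f_0=\sum_{a\in V}\frac{\mathbf 1_{Z_\varepsilon(a)}}{|Z_\varepsilon(a)|},\qquad
g=\sum_{p\in U}\frac{\mathbf 1_{Z_\delta(p)}}{|Z_\delta(p)|}.$$
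The cells in each sum are disjoint, so Lemma 4.1 gives
$$\|f_0\|_{L^2}^2\le(Cd/\varepsilon)^d\sqrt\varepsilon\,|K^\circ|,\qquad \|g\|_{L^2}^2\le(Cd/\delta)^d\sqrt\delta\,|K|. \tag{5.1}$$

To match the two scales, we spread $f_0$ radially. Let $m=\lceil\frac12\sqrt{\delta/\varepsilon}\rceil$ and $t_j=1+2j\sqrt\varepsilon$ for $0\le j<m$. Then $1\le t_j\le1+\sqrt\delta\le2$. Put
$$f(z)=\sum_jf_0(z/t_j).$$
By (2.2), the summands are supported in disjoint shells. Hence $\|f\|_{L^2}^2\le2^dm\|f_0\|_{L^2}^2$.

Suppose that $\ell_p(a)\le18\delta$, and let $z\in Z_\varepsilon(a)$ and $v\in Z_\delta(p)$. Applying (2.2) in each variable gives $D(z,v)\le75\delta$. It also shows that $\|z\|$ and $\|v\|_*$ are within $\sqrt\delta/2$ of $1$. For $1\le t\le1+\sqrt\delta$ we obtain
$$D(tz,v)=tD(z,v)+\tfrac12(t-1)\big(t\|z\|^2-\|v\|_*^2\big)\le153\,\delta .$$

So each counted pair and each $j$ contribute $t_j^d\ge1$ to $\iint_{D\le153\delta}fg$. From (3.2) and (5.1),
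$$mI\le(C\delta/d)^{d/2}\cdot\sqrt m\,(Cd)^d(\varepsilon\delta)^{-d/2}(\varepsilon\delta)^{1/4}\big(|K||K^\circ|\big)^{1/2}.$$
By (V1) the powers of $d$ cancel. Since $m\ge\frac12\sqrt{\delta/\varepsilon}$,
$$I\le C^d\,m^{-1/2}\varepsilon^{-d/2}(\varepsilon\delta)^{1/4}\le C^d\varepsilon^{-(d-1)/2}.$$

For (a), note from (2.2) that the cells lie in $2K$ or $2K^\circ$. Lemma 4.1 then bounds the cardinality of a $\delta$-separated set in terms of $K$ and $\delta$, so nets exist. Given a $\delta$-separated set in one boundary, choose a $\delta$-net of the other boundary. By (2.4), each point of the given set occurs in a pair counted in (b) with $\varepsilon=\delta$. This proves (a). $\square$

### 5.2. Proof of Theorem 2.3

*The size.* If $p$ is a crowded centre, more than $M$ points $a\in V$ satisfy $\ell_p(a)\le9\varepsilon$. If $p$ is a centre in $E_j$ with $j<J$, then $n_{j+1}(p)>M$, so more than $M$ points satisfy $\ell_p(a)\le18\delta_j$.

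By Proposition 2.2(b), each of these nets has at most $C^d\varepsilon^{-(d-1)/2}/M\le C^dM$ points. The net of $E_J$ has at most $C^d$ points by part (a). The total number $L$ of centres therefore satisfies
$$L\le C^dM\log(1/\varepsilon).$$

Choose all the values $\chi_t(a)$ independently and uniformly. For $a\in R(p)$, the events $t\notin G(p,a)$ are independent as $t$ varies. Each has probability at most $\#N(p)/(4M)\le1/4$. By Hoeffding's inequality, (2.6) fails for a given pair $(p,a)$ with probability at most $e^{-T/8}$.

There are at most $ML$ such pairs. Hence suitable colourings exist with
$$T=\lceil8\ln(2ML)\rceil\le Cd\log(1/\varepsilon).$$
The size of (2.7) is at most $4MT+5^dL$, which is within the stated bound.

*The outer inclusion.* Let $(x,y)$ satisfy (2.7), and let $u\in\partial K^\circ$. Choose a centre $p$ with $u\in\operatorname{conv}W(p)$. The constraints belonging to $p$ are affine in $w$, so they also hold with $u$ in place of $w$.

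If $p$ is crowded, this gives $\ell_u(x)\ge-\varepsilon/2$. If $p$ is ordinary, it gives
$$\ell_u(x)\ge\sum_{a\in R(p)}\lambda_{p,a}(y)\,\ell_u(a)\ge0 .$$
Since $u$ was arbitrary, $x\in(1+\varepsilon/2)K$.

*The inner inclusion.* Let $b\in V$. Set $y_{t,k}=1$ if $k=\chi_t(b)$, and $y_{t,k}=0$ otherwise. We check that $(b,y)$ satisfies (2.7). The constraints at crowded centres follow from (2.5).

Let $p$ be ordinary, $\delta=\delta(p)$ and $w\in W(p)$. There are three cases.

1. Suppose $b\in R(p)$. By the definition of $G$, we have $\lambda_{p,b}(y)=1$ and $\lambda_{p,a}(y)=0$ for $a\ne b$. The constraint holds with equality.

2. Suppose $b\in N(p)\setminus R(p)$. Then every $\lambda_{p,a}(y)$ vanishes. Since $\ell_p(b)>\delta$, (2.5) gives $\ell_w(b)\ge0$.

3. Suppose $b\notin N(p)$. For each $t$, the points $a\in R(p)$ with $t\in G(p,a)$ have distinct colours under $\chi_t$. Together with (2.6), this gives $\sum_a\lambda_{p,a}(y)\le2$. By (2.5), $\ell_w(a)\le2\delta$ for $a\in R(p)$, while $\ell_w(b)>4\delta$. So the constraint holds.

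Thus $V\subseteq Q$. By (2.4), the support function of $\operatorname{conv}V$ is at least $1-\varepsilon/4$ on $\partial K^\circ$. Hence $(1-\varepsilon/4)K\subseteq\operatorname{conv}V\subseteq Q$. $\square$

### 5.3. Proofs of Theorem 1.1 and Corollary 1.2

The solution set of (2.7) is bounded, so it is a polytope. Take $P=(1-\varepsilon/4)^{-1}Q$. Since $1+\varepsilon/2\le(1+\varepsilon)(1-\varepsilon/4)$, Theorem 1.1 follows from Theorem 2.3. $\square$

For the corollary, write $A_{ij}=\langle a_i,b_j\rangle$ with the $a_i$ spanning $\mathbb R^r$. Let $K$ be the convex hull of $0$ and the $a_i$, and let $z$ be its centroid. Theorem 1.1 gives a polytope $P$ with $K\subseteq P\subseteq z+(1+\varepsilon)(K-z)$.

Since $0\le\langle\cdot,b_j\rangle\le1$ on $K$, the function $\langle\cdot,b_j\rangle+\varepsilon$ is nonnegative on $P$. By Farkas' lemma, on the solution set of the lifted LP it is a nonnegative combination of the constant $1$ and the slacks of the inequalities. Evaluating at lifts of the $a_i$ gives a nonnegative factorization with at most $\operatorname{xc}(P)+1$ terms. $\square$

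## 6. Appendix: The lower bound

We use two known facts.

- **(F1)** Suppose $Q$ has a semidefinite lift with blocks of sizes $r_1,\dots,r_s$. Let $x_i\in Q$, and let $g_j$ be affine functions that are nonnegative on $Q$. Then $g_j(x_i)=\operatorname{tr}(A_iB_j)$ for positive semidefinite block diagonal matrices $A_i,B_j$ with block sizes $r_1,\dots,r_s,1$. This is the factorization theorem of [GPT]. It follows from conic duality after restricting to the smallest face of the cone that contains the lift.
- **(F2)** If a matrix with entries in $[0,\Delta]$ has a factorization $\operatorname{tr}(A_iB_j)$ by positive semidefinite $r\times r$ matrices, then it has one in which all factors have operator norm at most $\sqrt{r\Delta}$ [BDP].

*Proof of Theorem 1.3.* For $\varepsilon>1/8$ the claim is trivial when $c$ is small, so assume $\varepsilon\le1/8$. Let $X$ be a maximal set of unit vectors with $|\langle x,x'\rangle|\le1-4\varepsilon$ for distinct $x,x'\in X$. Balls of radius $\sqrt{8\varepsilon}$ about the points of $\pm X$ cover the sphere, so
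$$\#X\ge c^d\varepsilon^{-(d-1)/2}.$$

For $\sigma\subseteq X$, let $K_\sigma$ be the convex hull of $\pm\sigma$ and the Euclidean ball of radius $1-4\varepsilon$. Suppose that every $K_\sigma$ has an $\varepsilon$-approximation $Q_\sigma$ with a lift of at most $m$ entries. Put $q=m+d+2$. We shall describe each $\sigma$ using $Cq^2\log(q/\varepsilon)$ bits.

For $v\in X\setminus\sigma$, we have $\langle\cdot,v\rangle\le(1+\varepsilon)(1-4\varepsilon)\le1-3\varepsilon$ on $Q_\sigma$. Apply (F1), and then (F2) to each block. This gives
$$1-3\varepsilon-\langle x,v\rangle=\operatorname{tr}(A_xB_v)\qquad(x\in\sigma,\ v\in X\setminus\sigma),$$
where the factors have squared Frobenius norm at most $2q$.

List the entries of the blocks, padding with zeros, and form the vectors
$$z_v=(1,v,B_v),\qquad \xi(x,A)=(3\varepsilon-1,x,A)$$
in $\mathbb R^q$. When $x\in X$ and $\|A\|_F^2\le2q$, both have Euclidean norm at most $\rho=2\sqrt q$.

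Among the $z_v$ choose a basis $\{z_v:v\in\mathcal I\}$ of their span that has maximal volume. By Cramer's rule, every $z_v$ is a combination of this basis with coefficients in $[-1,1]$. Round each basis vector to a point $\tilde z_v$ of a fixed $\eta$-net of the ball of radius $\rho$, where $\eta=\varepsilon/(q\rho)$.

We claim that $x\in X$ belongs to $\sigma$ exactly when some positive semidefinite $A$ with the given block sizes satisfies
$$\|A\|_F^2\le2q,\qquad |\langle\tilde z_v,\xi(x,A)\rangle|\le\eta\rho\quad\text{for all }v\in\mathcal I .$$
If $x\in\sigma$, take $A=A_x$. Conversely, suppose $x\notin\sigma$ and such an $A$ exists. Expanding $z_x$ in the basis gives $|\langle z_x,\xi(x,A)\rangle|\le2q\eta\rho=2\varepsilon$. This contradicts
$$\langle z_x,\xi(x,A)\rangle=3\varepsilon+\operatorname{tr}(AB_x)\ge3\varepsilon .$$

So the block sizes and the at most $q$ rounded vectors determine $\sigma$. There are at most $2^{m+1}$ choices of block sizes, and the net can be taken to have at most $(3\rho/\eta)^q$ points. Counting the subsets $\sigma$ gives
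$$\#X\le Cq^2\log(q/\varepsilon).$$
Either $q\ge\varepsilon^{-d}$ or $\log(q/\varepsilon)\le(d+1)\log(1/\varepsilon)$. In both cases $q\ge c^d\varepsilon^{-(d-1)/4}/\sqrt{\log(1/\varepsilon)}$. Since $q\le(d+3)m$, the theorem follows. $\square$

## 7. Conclusions

The worst-case size of a lifted LP that approximates a convex body in $\mathbb R^d$ within $\varepsilon$ is $\varepsilon^{-(d-1)/4}$, up to a factor exponential in $d$ and a power of $\log(1/\varepsilon)$. This is the square root of the size needed without auxiliary variables. The proof rests on writing the slack as a sum of $d$ slacks of one variable. That representation controls the number of near contacts between points and supporting hyperplanes without any assumption on curvature.

Some questions are not settled here. Theorems 1.1 and 1.3 differ by a factor $\log^{3/2}(1/\varepsilon)$ and in the base of the exponential in $d$. Our results concern approximation, so they do not decide the conjecture of [KSZ] on exact lifts. Finally, if a semidefinite lift is measured by the order of its matrix instead of its number of entries, our theorems only place the optimal exponent for arbitrary bodies between $(d-1)/8$ and $(d-1)/4$.

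## References

[AAFM] R. Arya, S. Arya, G. da Fonseca and D. Mount. Optimal bound on the combinatorial complexity of approximating polytopes. *ACM Trans. Algorithms* 18 (2022).

[B] A. Barvinok. Thrifty approximations of convex bodies by polytopes. *Int. Math. Res. Not.* (2014).

[BDP] J. Briët, D. Dadush and S. Pokutta. On the existence of 0/1 polytopes with high semidefinite extension complexity. *Math. Program.* 153 (2015).

[BHKL] A. E. Black, C. Hertrich, S. Kober and G. Loho. Two linear programs are better than one. arXiv:2610.15909.

[BI] E. M. Bronshtein and L. D. Ivanov. The approximation of convex sets by polyhedra. *Siberian Math. J.* 16 (1975).

[BM] J. Bourgain and V. Milman. New volume ratio properties for convex symmetric bodies in $\mathbb R^n$. *Invent. Math.* 88 (1987).

[BN] A. Ben-Tal and A. Nemirovski. On polyhedral approximations of the second-order cone. *Math. Oper. Res.* 26 (2001).

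[BV] A. Barvinok and E. Veomett. The computational complexity of convex bodies. *Contemp. Math.* 453 (2008).

[D] R. M. Dudley. Metric entropy of some classes of sets with differentiable boundaries. *J. Approx. Theory* 10 (1974).

[GPT] J. Gouveia, P. Parrilo and R. Thomas. Lifts of convex sets and cone factorizations. *Math. Oper. Res.* 38 (2013).

[HN] J. W. Helton and J. Nie. Semidefinite representation of convex sets. *Math. Program.* 122 (2010).

[KSZ] M. Kwan, L. Sauermann and Y. Zhao. Extension complexity of low-dimensional polytopes. *Trans. Amer. Math. Soc.* 375 (2022).

[MP] V. Milman and A. Pajor. Entropy and asymptotic geometry of non-symmetric convex bodies. *Adv. Math.* 152 (2000).

[NNR] M. Naszódi, F. Nazarov and D. Ryabogin. Fine approximation of convex bodies by polytopes. *Amer. J. Math.* 142 (2020).

[R] T. Rothvoß. Some 0/1 polytopes need exponential size extended formulations. *Math. Program.* 142 (2013).

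[RS] C. A. Rogers and G. C. Shephard. The difference body of a convex body. *Arch. Math.* 8 (1957).

[S] Y. Shitov. Sublinear extensions of polygons. arXiv:1412.0728.
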